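# A short proof of the half-entropy bound for semiclassical measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivière proved that every semiclassical measure on an Anosov surface has entropy at least half its average positive Lyapunov exponent. We give a short proof based on Hadamard's three lines theorem and semiclassical calculus for fixed times. The proof works in every dimension, so it also gives the bound conjectured by Anantharaman and Nonnenmacher for all Anosov manifolds.

## 1. Introduction

Let $M$ be a closed smooth Riemannian manifold of dimension $m+1\ge2$ whose geodesic flow $g^t$ on $S^*M$ is Anosov. Let $E^u$ be the unstable bundle and put
$$J_t(\rho)=\big|\det dg^t|_{E^u(\rho)}\big|.$$
A *semiclassical measure* is a measure $\mu$ such that, for some sequence $h\to0$ and some unit vectors $\psi_h\in L^2(M)$ with $-h^2\Delta\psi_h=\psi_h$,
$$\langle \operatorname{Op}_h(a)\psi_h,\psi_h\rangle\to\int a\,d\mu\qquad\text{for all }a\in C_c^\infty(T^*M).$$
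It is a flow-invariant probability measure on $S^*M$.

**Theorem 1.** *The Kolmogorov–Sinai entropy of every semiclassical measure satisfies*
$$h_{\rm KS}(\mu,g^1)\ \ge\ \frac12\int_{S^*M}\log J_1\,d\mu .$$

The integral is the $\mu$-average of the sum of the positive Lyapunov exponents. For $m=1$ this is exactly the main theorem of Rivière [R1], whose Jacobian $J^u$ is $1/J_1$.

### Previous results

Anantharaman [A1] proved that the entropy is positive. Anantharaman and Nonnenmacher [AN] proved Theorem 1 in constant curvature. With Koch [AKN], they obtained the general lower bound $\int\log J_1\,d\mu-m\lambda_{\max}/2$, where $\lambda_{\max}$ is the maximal expansion rate. Theorem 1 is conjectured in [AN, AKN].

Rivière proved the conjecture for Anosov surfaces [R1], noting that his argument extends to isotropic expansion in higher dimensions. He then adapted it to nonpositively curved surfaces [R2]. Gutkin [G] proved an analogue for some quantized interval maps. See [N1, N2] for surveys. I know of no other proof for surfaces, and of no earlier proof for general Anosov manifolds.

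The proof in [R1] combines the entropic uncertainty principle with a sharp dispersion estimate quoted from [A1, AN, AKN]. It then descends from times of order $\log(1/h)$ to fixed times by approximate subadditivity. This last step needs evolved cutoffs to almost commute, which holds only up to an Ehrenfest time that depends on the orbit. It is handled with stopping times, a suspension flow, Abramov's formula, and an Egorov theorem for long products in $h$-dependent symbol classes.

### What is new

1. **One interpolation argument replaces the uncertainty principle and the whole subadditivity step** (Section 3). We put complex weights on a propagator of fixed duration, raise it to a high power, and apply the three lines theorem. No commutation over long times is needed. We can therefore use times $K\log(1/h)$ with $K$ arbitrarily large, and the Ehrenfest time never appears.

2. **A crude dispersion estimate suffices, and we prove it in full** (Section 4). Since $K$ is arbitrary, any fixed power of $h$ may be lost. One commutator identity and the Sobolev inequality then replace the iterated WKB expansion and the microscopic energy cutoffs.

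3. **The theorem holds in every dimension**, with the same proof.

Several ingredients have precedents. Obtaining entropy by differentiating an interpolation inequality at an endpoint goes back to Hirschman [H], and underlies the uncertainty principle of [MU]. Summing dispersion estimates over words, with or without weights, is the method of [A1, NZ, S]. Commuting with operators whose symbols vanish on an unstable manifold is an idea I take from Dyatlov [D]. The iteration with two norms follows Lasota and Yorke [LY]. No result of these papers is used. Beyond elementary analysis and basic properties of entropy, we use only the facts in Section 2.

## 2. Notation and standard facts

Let $\pi:T^*M\to M$ be the projection. Fix a Riemannian metric on $T^*M$, with balls $B(\rho,\delta)$. The integral in Theorem 1 does not depend on this choice. Extend $g^t$ to $T^*M\setminus0$ as the Hamiltonian flow of $|\xi|$. It commutes with dilations in $\xi$ and preserves the form $\xi\cdot dx$.

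Fix an integer $T\ge2$ such that
$$\|dg^{-t}|_{E^u}\|\le\frac1{4m}\qquad\text{for all }t\ge T-1, \tag{1}$$
and put
$$G=g^T,\qquad J=J_T,\qquad U=\exp\big(-\mathrm iT(\sqrt{-\Delta}-h^{-1})\big).$$
The operator $U$ is unitary and $U\psi_h=\psi_h$. Norms without subscripts are $L^2(M)$ norms or the corresponding operator norms.

**Semiclassical calculus** ([Z], [DZ, Appendix E]). Let $\Psi$ be the class of compactly microlocalized $h$-pseudodifferential operators whose symbols have expansions in nonnegative integer powers of $h$, and whose wavefront set $\operatorname{WF}$ lies in $\{1/2<|\xi|<2\}$. Write $\sigma$ for the principal symbol.

* **(S1)** $\Psi$ is an algebra, stable under composition with semiclassical differential operators. Principal symbols multiply, and $\operatorname{WF}(AA')\subset\operatorname{WF}(A)\cap\operatorname{WF}(A')$. If $\sigma(A)=0$, then $A\in h\Psi$. If $\operatorname{WF}(A)=\emptyset$, then $\|A\|=O(h^\infty)$.
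* **(S2)** $\|A\|\le\sup|\sigma(A)|+O(h^{1/2})$.
* **(S3)** For $\chi\in C_c^\infty((1/2,2))$, the operator $\chi(h\sqrt{-\Delta})$ lies in $\Psi$ and has principal symbol $\chi(|\xi|)$.
* **(S4)** (Egorov's theorem.) The map $A\mapsto U^{-1}AU$ is an automorphism of $\Psi$. It changes the principal symbol to $\sigma(A)\circ G$ and the wavefront set to $G^{-1}\operatorname{WF}(A)$.

These statements hold uniformly over bounded families of symbols.

**Anosov geodesic flows** ([FH, HPS] for (H1) and (H3); [K] and [P, Chapter 2] for (H2)).

* **(H1)** The strong unstable manifolds $W^u(q)$ are smooth and tangent to $E^u$, and $g^tW^u(q)=W^u(g^tq)$. A disc of uniform size about $q$ in $W^u(q)$ has a parametrization $u_q$ by a fixed ball in $\mathbb R^m$, with $u_q(0)=q$ and $du_q(0)$ an isometry. The maps $u_q$ are bounded in $C^\infty$ uniformly in $q$.
* **(H2)** If $X$ generates the flow, then $d\pi$ is injective on $\mathbb RX\oplus E^u$.
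* **(H3)** (Shadowing.) For each $\delta_1>0$ there is $\delta_2>0$ with the following property. Given a finite sequence $\rho_j\in S^*M$ with $d(G\rho_{j-1},\rho_j)<\delta_2$, there are $q_j\in S^*M$ and times $t_j$ with $q_j=g^{t_j}q_{j-1}$, $|t_j-T|<\delta_1$ and $d(q_j,\rho_j)<\delta_1$.

## 3. Proof of the theorem

Let $\varepsilon,\delta>0$. Consider a finite set $I$, points $\rho_i\in S^*M$, and $h$-independent cutoffs $a_i\in C_c^\infty(B(\rho_i,\delta);[0,1])$ for $i\in I$. Put
$$A_i=\operatorname{Op}_h(a_i),\qquad w_i=e^{2\varepsilon}J(\rho_i)^{-1/2}.$$
For a word $\alpha=(\alpha_0,\dots,\alpha_{n-1})\in I^n$, put
$$W_\alpha=UA_{\alpha_{n-1}}\cdots UA_{\alpha_0},\qquad a_\alpha=\prod_{j<n}a_{\alpha_j}\circ G^j,\qquad w_\alpha=\prod_{j<n}w_{\alpha_j}.$$

The next statement is a weak form of the hyperbolic dispersion estimate of [A1, AN, NZ, A2]. It is proved in Section 4.

**Proposition 2.** *There is an integer $k$ such that the following holds for every $\varepsilon>0$ and all sufficiently small $\delta>0$. For every family $(\rho_i,a_i)$ as above and every $K>0$, there are $C,h_0>0$ such that*
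$$\|W_\alpha\|\le Ch^{-k}w_\alpha$$
*for all $h<h_0$ and all words of length at most $K\log(1/h)$.*

Fix $\varepsilon>0$ and such a $\delta$. The following proposition is the main step.

**Proposition 3.** *Suppose that $\sum_i a_i=\chi(|\xi|)$, where $\chi\in C_c^\infty((1/2,2);[0,1])$ and $\chi(1)=1$. Let $N\ge1$, and put $p_\alpha=\int a_\alpha\,d\mu$ for $\alpha\in I^N$. Then*
$$-\sum_{\alpha\in I^N}p_\alpha\log p_\alpha\ \ge\ -\sum_{\alpha\in I^N}p_\alpha\log w_\alpha. \tag{2}$$

*Proof.* Let $(\nu_\alpha)$ be a strictly positive probability vector on $I^N$, and put $c_\alpha=\log(\nu_\alpha/w_\alpha)$. Fix $K>0$, let $n=\lfloor K\log(1/h)\rfloor$, and define
$$S(z)=\sum_{\alpha\in I^N}e^{zc_\alpha}W_\alpha,\qquad \Phi(z)=\langle S(z)^n\psi_h,\psi_h\rangle .$$
For each $h$, the function $\Phi$ is entire and bounded on the strip $0\le\operatorname{Re}z\le1$. Since $N$ is fixed, (S1) and (S4) show that $U^{-N}W_\alpha\in\Psi$, with principal symbol $a_\alpha$.

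*The line $\operatorname{Re}z=0$.* Here the operators $U^{-N}S(z)$ form a bounded family in $\Psi$. Their principal symbols have modulus at most $\sum_\alpha a_\alpha=\chi(|\xi|)^N\le1$. By (S2), uniformly on this line,
$$|\Phi(z)|\le(1+Ch^{1/2})^n.$$

*The line $\operatorname{Re}z=1$.* Expand $S(z)^n$ into words of length $nN$, and apply Proposition 2 with $KN$ in place of $K$:
$$|\Phi(z)|\le Ch^{-k}\Big(\sum_{\alpha\in I^N}e^{c_\alpha}w_\alpha\Big)^n=Ch^{-k}.$$

The three lines theorem now gives
$$\log|\Phi(s)|\le Cnh^{1/2}+s\big(k\log(1/h)+C\big),\qquad 0\le s\le1. \tag{3}$$

*The value at $s=h^{1/4}$.* By (S1) and (S3),
$$S(0)=\Big(U\sum_iA_i\Big)^N=V+O(h),\qquad V=\big(U\chi(h\sqrt{-\Delta})\big)^N.$$
Here $\|V\|\le1$ and $V\psi_h=V^*\psi_h=\psi_h$. Write $S(s)=V+E$, so that $E=sS'(0)+O(s^2)$ and $\|E\|=O(s)$.

Expand $(V+E)^n$. Each of the $n$ terms with exactly one factor $E$ contributes $\langle E\psi_h,\psi_h\rangle$ to $\Phi(s)$. Since $ns\to0$, the terms with at least two factors $E$ have total norm at most
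$$(1+\|E\|)^n-1-n\|E\|=O(n^2s^2).$$
Moreover $\langle W_\alpha\psi_h,\psi_h\rangle=\langle U^{-N}W_\alpha\psi_h,\psi_h\rangle\to p_\alpha$. Therefore
$$\Phi(s)=1+ns\Big(\sum_\alpha c_\alpha p_\alpha+o(1)\Big). \tag{4}$$

Insert (4) into (3), divide by $ns$, and let $h\to0$. We obtain $\sum_\alpha c_\alpha p_\alpha\le k/K$. Since $K$ is arbitrary,
$$\sum_\alpha p_\alpha\log\nu_\alpha\le\sum_\alpha p_\alpha\log w_\alpha .$$
As $(p_\alpha)$ is a probability vector, we may let $\nu\to p$. This gives (2). ∎

*Proof of Theorem 1.* Decrease $\delta$ so that $|\log J(\rho)-\log J(\rho')|\le\varepsilon$ whenever $d(\rho,\rho')<\delta$. Take a finite partition $(Q_i)_{i\in I}$ of $S^*M$ into nonempty Borel sets of diameter less than $\delta$, and choose $\rho_i\in Q_i$. Fix $N$, and put $Q_\alpha=\bigcap_{j<N}G^{-j}Q_{\alpha_j}$.

Choose compact sets $F_i\subset Q_i$. The open sets $B(\rho_i,\delta)\setminus\bigcup_{l\ne i}F_l$ cover $S^*M$. Take a subordinate smooth partition of unity near $S^*M$, and multiply it by $\chi(|\xi|)$ with $\chi$ supported close to $1$. This gives cutoffs $a_i$ as in Proposition 3, with $a_i=\mathbf 1_{Q_i}$ on $F=\bigcup_lF_l$. By invariance of $\mu$,
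$$|p_\alpha-\mu(Q_\alpha)|\le N\big(1-\mu(F)\big).$$
By inner regularity, $\mu(F)$ can be taken arbitrarily close to $1$. So (2) holds with $\mu(Q_\alpha)$ in place of $p_\alpha$. Using invariance again,
$$-\frac1N\sum_{\alpha\in I^N}\mu(Q_\alpha)\log\mu(Q_\alpha)\ \ge\ -\sum_i\mu(Q_i)\log w_i\ \ge\ \frac12\int\log J\,d\mu-3\varepsilon .$$
As $N\to\infty$, the left side tends to the entropy of $G$ with respect to $(Q_i)$. This is at most $h_{\rm KS}(\mu,G)=T\,h_{\rm KS}(\mu,g^1)$. Since $\int\log J\,d\mu=T\int\log J_1\,d\mu$ and $\varepsilon$ is arbitrary, the theorem follows. ∎

## 4. Proof of the dispersion estimate

We follow one orbit that shadows the word, and differentiate along its unstable horospheres, the projections of its strong unstable manifolds. Propagation contracts these derivatives (Lemma 5). A function with controlled derivatives has little mass on the small set that survives many cutoffs (Lemma 6).

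Fix an integer $k>m/2$ such that
$$2^{2-k}\le\min_{S^*M}J^{-1/2}. \tag{5}$$

### 4.1. Horospherical coordinates

For $q\in S^*M$, put $\Lambda_q(r,y)=g^ru_q(y)$, where $(r,y)\in\mathbb R\times\mathbb R^m$ is small. By (H1), (H2) and compactness, $\pi\circ\Lambda_q$ defines coordinates $(r,y)$ on a neighbourhood of $\pi(q)$ of uniform size. These charts and their inverses are bounded in $C^\infty$ uniformly in $q$. Let $(\tau,\eta)$ be the dual variables.

The form $\xi\cdot dx$ equals $1$ on $X$. It vanishes on $E^u$, because it is invariant and $E^u$ contracts in backward time. Thus $\Lambda_q^*(\xi\cdot dx)=dr$. In coordinates this says
$$\Lambda_q(r,y)=(r,y;1,0). \tag{6}$$
In particular, the boxes $\Omega_q(\kappa)=\{|r|,|y|,|\tau-1|,|\eta|<\kappa\}$ are neighbourhoods of $q$ in $T^*M$.

**Lemma 4.** *Given $\varepsilon>0$, the following holds for all sufficiently small $\kappa>0$. Let $q'=g^tq$ with $|t-T|<\kappa$. Then $G$ maps $\Omega_q(2\kappa)$ into the chart of $q'$, whose coordinates we mark with primes. On $\Omega_q(2\kappa)$:*

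*(a) $G(r,y;\tau,0)=(r+T-t,\phi(y);\tau,0)$, where $\phi$ is injective and $|\det d\phi(y)|\ge e^{-2\varepsilon}J(\rho)$ for every $\rho\in\Omega_q(\kappa)\cap S^*M$.*

*(b) $\eta'_p\circ G=\sum_{l=1}^mc_{pl}\,\eta_l$ for $1\le p\le m$, where $|c_{pl}|\le\frac1{2m}$.*

*The functions $\phi$ and $c_{pl}$ are bounded in $C^\infty$ uniformly in $q$ and $t$.*

*Proof.* Put $\phi=u_{q'}^{-1}\circ g^t\circ u_q$. Then $G\Lambda_q(r,y)=\Lambda_{q'}(r+T-t,\phi(y))$. The formula in (a) follows from (6) and homogeneity. The derivative bounds follow from those on the charts. The Jacobian bound holds for small $\kappa$, because $|\det d\phi(0)|=J_t(q)$ and $J_t(q)$ is continuous in $(t,q)$.

By (a), $\eta'\circ G$ vanishes when $\eta=0$. So the identity in (b) holds with the matrix
$$c=\int_0^1\partial_\eta(\eta'\circ G)(r,y;\tau,s\eta)\,ds.$$
The map $G$ preserves $d\tau\wedge dr+d\eta\wedge dy$. Evaluating this form on the pairs $(\partial_{\eta_l},\partial_{y_p})$ at $q$, and using (a), gives $c(q)^{\mathsf T}d\phi(0)=\mathrm{Id}$. Hence $\|c(q)\|\le\frac1{4m}$ by (1). The bound in (b) follows for small $\kappa$. ∎

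Fix such a $\kappa$, small enough that all the boxes $\Omega_q(2\kappa)$ lie in $\{2/3<|\xi|<3/2\}$.

### 4.2. A reference orbit and its norms

Fix a word $\alpha$ of length $n\le K\log(1/h)$. Write $A_j,a_j,\rho_j$ for $A_{\alpha_j},a_{\alpha_j},\rho_{\alpha_j}$, and put
$$v_j=e^{\varepsilon}J(\rho_j)^{-1/2},\qquad\text{so that}\qquad w_\alpha=e^{\varepsilon n}v_0\cdots v_{n-1}.$$
Constants and thresholds for $h$ may depend on $\varepsilon$, $K$ and the finite family of cutoffs. By the uniform bounds of §4.1, they do not depend on the word or on the position $j$ in it.

Each $A_j$ has norm at most $2$ for small $h$. Both $2^n$ and $w_\alpha^{-1}$ are bounded by a fixed power of $1/h$. So changing factors of $W_\alpha$ by $O(h^\infty)$ does not affect Proposition 2. This permits two reductions.

* After multiplying $A_j$ on the left by a cutoff equal to $1$ near $\pi(\operatorname{supp}a_j)$, we may assume that it takes values in $C_c^\infty(\pi B(\rho_j,\delta))$.
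* We may assume that $G(\operatorname{supp}a_{j-1})$ meets $\operatorname{supp}a_j$ for every $j\ge1$. Otherwise $A_jUA_{j-1}=O(h^\infty)$, by (S1) and (S4).

Then $G^{-1}B(\rho_j,\delta)$ lies within $O(\delta)$ of $\rho_{j-1}$, and $d(G\rho_{j-1},\rho_j)=O(\delta)$, with constants depending only on $G$. If $\delta$ is small in terms of $\kappa$, (H3) gives points $q_j=g^{t_j}q_{j-1}$ with $|t_j-T|<\kappa$ and
$$B(\rho_j,\delta)\subset\Omega_j,\qquad G^{-1}B(\rho_j,\delta)\subset\Omega_{j-1},\qquad\text{where }\Omega_j=\Omega_{q_j}(\kappa). \tag{7}$$

Let $\mathcal X_j=C_c^\infty(\pi\Omega_j)$. This space contains the range of $A_j$. Using the chart of $q_j$ and $D=-\mathrm i\partial$, define
$$\|f\|_j=\|f\|+\max_{|\gamma|=k}\|D_y^\gamma f\|,\qquad f\in\mathcal X_j.$$
The Fourier transform in $y$ gives, for every $s>0$,
$$\|D_y^\gamma f\|\le s\|f\|_j+C_s\|f\|\qquad(|\gamma|<k). \tag{8}$$
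The embedding $H^k(\mathbb R^m)\subset L^\infty$, applied on each slice $r=\text{const}$, gives
$$\|\mathbf 1_E(y)f\|\le C|E|^{1/2}\|f\|_j\qquad\text{for measurable }E\subset\mathbb R^m. \tag{9}$$
We regard each $D_{y_l}$ as a differential operator on $M$ by multiplying it by a cutoff equal to $1$ on $\pi\Omega_{q_j}(2\kappa)$. This does not change its action on $\mathcal X_j$.

### 4.3. Two estimates

**Lemma 5.** *For small $h$ and all $f\in\mathcal X_{j-1}$,*
$$\|A_jUf\|_j\le2^{1-k}\|f\|_{j-1}+C\|f\|.$$

*Proof.* Use unprimed coordinates at $q_{j-1}$ and primed coordinates at $q_j$. Let $Z=G^{-1}(\operatorname{supp}a_j)\subset\Omega_{j-1}$, and let $\Psi_Z$ consist of the operators in $\Psi$ with wavefront set in $Z$.

Given $R\in\Psi_Z$ and $1\le p\le m$, put $R_l=\operatorname{Op}_h(c_{pl}\,\sigma(R))\in\Psi_Z$. By (S1) and (S4), the operator
$$U^{-1}\big(hD_{y'_p}\,URU^{-1}\big)U-\sum_{l=1}^mR_l\,hD_{y_l}$$
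belongs to $\Psi_Z$. Its principal symbol is $(\eta_p'\circ G-\sum_lc_{pl}\eta_l)\,\sigma(R)$, which vanishes by Lemma 4(b). So the operator equals $hR_0$ with $R_0\in\Psi_Z$. Thus
$$D_{y'_p}UR=\sum_{l=1}^mUR_lD_{y_l}+UR_0,\qquad |\sigma(R_l)|\le\frac{|\sigma(R)|}{2m}\quad(1\le l\le m). \tag{10}$$

Now $A_jU=UR$ with $R\in\Psi_Z$ and $|\sigma(R)|\le1$. For $|\gamma|=k$, apply (10) $k$ times to $D_{y'}^\gamma UR$. This produces $(m+1)^k$ terms of the form $UR'D_y^\beta$, with $|\beta|\le k$ and $R'$ in a bounded subset of $\Psi$. Exactly $m^k$ of them have $|\beta|=k$, and for these $|\sigma(R')|\le(2m)^{-k}$. By (S2),
$$\|A_jUf\|_j\le(2^{-k}+Ch^{1/2})\|f\|_{j-1}+C\sum_{|\beta|<k}\|D_y^\beta f\|.$$
Inequality (8) finishes the proof. ∎

**Lemma 6.** *There is a constant $C_1$, independent of $\ell$, with the following property. For each $\ell\ge0$ there is $h_\ell>0$ such that, for $h<h_\ell$, $j+\ell<n$ and $f\in\mathcal X_j$,*
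$$\|A_{j+\ell}U\cdots A_{j+1}Uf\|\le C_1\,v_j\cdots v_{j+\ell-1}\,\|f\|_j .$$

*Proof.* The case $\ell=0$ is trivial. Let $\ell\ge1$, and relabel so that $j=0$. The product equals $U^\ell R$, where $R\in\Psi$ has principal symbol
$$b=\prod_{i=1}^\ell a_i\circ G^i.$$
This symbol is supported in $\Omega_0$ by (7). By (S2), $\|R\|\le2$ once $h$ is small in terms of $\ell$.

Let $\phi_i$ be the map of Lemma 4 for the pair $(q_{i-1},q_i)$. Put $y^{(0)}=y$ and $y^{(i)}=\phi_i(y^{(i-1)})$. Let $E$ be the open set of $y$ for which $y^{(0)},\dots,y^{(\ell)}$ are all defined and have norm less than $2\kappa$. By Lemma 4(a), the map $y\mapsto y^{(\ell)}$ sends $E$ injectively into a fixed ball, with Jacobian at least $(v_0\cdots v_{\ell-1})^{-2}$. Hence
$$|E|^{1/2}\le Cv_0\cdots v_{\ell-1}, \tag{11}$$
with $C$ independent of $\ell$.

Take $\theta\in C_c^\infty((-2\kappa,2\kappa);[0,1])$ equal to $1$ on $[-\kappa,\kappa]$. Define a smooth function on $M$ by
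$$\zeta(r,y)=\theta(r)\prod_{i=0}^\ell\theta(|y^{(i)}|)\quad\text{for }y\in E,\qquad \zeta=0\quad\text{elsewhere}.$$

Suppose that $(r,y;\tau,0)\in\operatorname{supp}b$. By (7), its image under $G^i$ lies in $\Omega_i$ for $0\le i\le\ell$. By Lemma 4(a) and induction, that image has $y$-coordinate $y^{(i)}$ and $\eta$-coordinate $0$. So $\zeta(r,y)=1$.

Thus $b(1-\zeta)$ vanishes on $\{\eta=0\}$. By Taylor's formula it equals $\sum_lb_l\eta_l$, where the $b_l\in C_c^\infty(\Omega_{q_0}(2\kappa))$ are uniformly bounded in $C^\infty$ for fixed $\ell$. By (S1),
$$R(1-\zeta)=h\sum_l\operatorname{Op}_h(b_l)D_{y_l}+O_\ell(h).$$
Together with (8), (9) and (11), this gives
$$\|Rf\|\le2\|\zeta f\|+\|R(1-\zeta)f\|\le\big(Cv_0\cdots v_{\ell-1}+O_\ell(h)\big)\|f\|_0,$$
with $C$ independent of $\ell$. The $v_i$ are bounded below, so the error term is absorbed when $h$ is small in terms of $\ell$. ∎

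### 4.4. Iteration

Let $\|f\|=1$. Put $f_0=A_0f$ and $f_j=A_jUf_{j-1}$, so that $f_j\in\mathcal X_j$ and $W_\alpha f=Uf_{n-1}$. Set
$$x_j=\frac{\|f_j\|}{v_0\cdots v_{j-1}},\qquad X_j=\frac{\|f_j\|_j}{v_0\cdots v_{j-1}} .$$
The operators $(hD_y)^\gamma A_0$ with $|\gamma|\le k$ are uniformly bounded, so $X_0\le Ch^{-k}$.

Fix $L\ge1$, and let $h$ be small in terms of $L$. Lemma 5, inequality (5) and Lemma 6 give
$$X_{j+1}\le\tfrac12X_j+C_2x_j,\qquad x_{j+\ell}\le C_1X_j\quad(0\le\ell\le L).$$
Iterate the first inequality and insert the second. This yields
$$X_{j+\ell}\le C_3X_j\quad(0\le\ell\le L),\qquad C_3=1+2C_1C_2.$$
The constant $C_3$ does not depend on $L$. We may therefore choose $L$ so that $C_3\le e^{\varepsilon L}$. Cutting the word into blocks of length $L$ and one shorter block gives $X_{n-1}\le C_3e^{\varepsilon n}X_0$. Since $v_{n-1}$ is bounded below,
$$\|W_\alpha f\|\le v_0\cdots v_{n-2}\,X_{n-1}\le Ch^{-k}e^{\varepsilon n}v_0\cdots v_{n-1}=Ch^{-k}w_\alpha .$$
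This proves Proposition 2 and completes the proof of Theorem 1. ∎
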